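\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{remn}{Remark on notation}
\numberwithin{equation}{section}

\newcommand{\act}{\mathbin{\scriptscriptstyle\bullet}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\gap}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inv}{^{-1}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\tF}{\mathrm{F}}
\newcommand{\tFP}{\mathrm{FP}}
\let\le=\leqslant
\let\ge=\geqslant

\begin{document}

\title{Left-orderable simple groups with prescribed finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every finitely generated subgroup~$K$ of Thompson's group~$F$ a simple group~$S(K)$ of increasing homeomorphisms of the line. Its elements are periodic diagrams whose strands wear colours from~$K$ and can be split like those of a parenthesized braid. We prove that $S(K)$ is of type~$\tF_n$ if and only if $K$ is. We deduce that, for every $n\ge1$, there exists a left-orderable, hence torsion-free, simple group that is of type~$\tF_n$ but not of type~$\tF_{n+1}$, and that finitely presented left-orderable simple groups fall into infinitely many quasi-isometry classes.
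\end{abstract}

\maketitle

The purpose of this paper is to show that torsion-free simple groups separate the finiteness properties~$\tF_n$. A group is of type~$\tF_n$ if it has a classifying space with a finite $n$-skeleton. Thus $\tF_1$ means finitely generated, $\tF_2$ means finitely presented, and $\tF_n$ implies the homological property~$\tFP_n$. We prove that, \emph{for every $n\ge1$, there exists a left-orderable simple group of type~$\tF_n$ that is not of type~$\tFP_{n+1}$}. More precisely, for each finitely generated subgroup~$K$ of Thompson's group~$F$, we construct a simple group~$S(K)$ that acts faithfully on the line, admits $K$ as a quasi-retract, and is of type~$\tF_n$ exactly when $K$ is (Proposition~\ref{P:Main}).

The first simple groups of type~$\tF_n$ but not~$\tF_{n+1}$, for $n\ge3$, are due to R.\,Skipper, S.\,Witzel and M.\,Zaremsky~\cite{SWZ}. Further families appear in~\cite{BeZ} and~\cite{LSW}. All these groups are built from Thompson's group~$V$ or its relatives, and they include every finite group. Finitely presented torsion-free simple groups were first obtained by M.\,Burger and S.\,Mozes~\cite{BuM}, and left-orderable ones by J.\,Hyde and Y.\,Lodha~\cite{HL2}. In both cases the groups are of type~$\tF_\infty$, that is, of type~$\tF_n$ for every~$n$. At the other end, there are finitely generated left-orderable simple groups that are not finitely presented~\cite{HL1,MBT}. This left open all intermediate cases: to our knowledge, no torsion-free simple group was known to be finitely presented without being of type~$\tF_\infty$.

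Our method has a parallel in P.\,Dehornoy's study of the group~$B_\bullet$ of parenthesized braids~\cite{Deh}, a group also introduced by M.\,Brin~\cite{Bri}. There, Artin's braid group is merged with~$F$ into one orderable group, by specifying what happens to a braid when a strand is split. Elements are written as shifted products, and they are recovered from their diagrams by pushing colours along the strands. Braiding removes the torsion of~$V$, but it does not give a simple group, since the pure parenthesized braids make a normal subgroup. Our diagrams have no crossings, but they too have a splitting rule and colourings. Our rule, which comes from an infinite shifted product, makes each colour produce a Thompson diagram, and forgetting the colours is then no homomorphism. Colours can nevertheless be pushed along the strands. This is used twice, once to transfer finiteness properties from~$K$ to~$S(K)$, and once to transfer them back.

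Several ingredients have a history. General splitting rules are studied in~\cite{WiZ}. The colouring complex of Section~\ref{SS:Complex} is a form of the germ complex of J.\,Belk, J.\,Hyde and F.\,Matucci~\cite{BHM}, and using a quasi-retraction for the negative result is the strategy of~\cite{SWZ}. From~\cite{HL2} we take the idea of a group of periodic homeomorphisms that does not contain the period, and that of studying it through its action on finite subsets of the circle. The new point is to reconcile such a period with the colours. In~\cite{HL2} it is obtained using two independent slopes, whereas our colours are invariant under one scaling only. We use instead a self-similar homeomorphism that normalizes all diagrams and changes no colour. It is akin to the exotic automorphisms of M.\,Brin and F.\,Guzm\'an~\cite{BrG}. No result from the papers mentioned so far is needed in the proofs. What we quote is the finiteness of a Higman--Thompson group (Lemma~\ref{L:Regular}) and the results listed in Section~\ref{SS:Tools}.

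\begin{remn}
Maps act on the left, so $gh$ means $h$ followed by~$g$. We put $[g,h]=ghg\inv h\inv$, and $G'$ is the commutator subgroup of~$G$. A short index follows the last section.
\end{remn}

\section{Coloured diagrams}\label{S:Diagrams}

Everywhere below, $A$ is the ring $\ZZ[\frac13]$ and $X$ is its ideal~$2A$. The points of~$X$ are called \emph{even}. An \emph{interval} is a closed interval of~$\RR$ with nonempty interior whose finite endpoints, if any, lie in~$A$.

\subsection{An informal description}

Cut two copies of the line into triadic intervals, which are alternately even and odd, and connect them in order by homothetic strands, as in~\cite[Section~1]{Deh} but with no crossing. Give each even strand a colour in a fixed subgroup~$K$ of~$F$. A strand may be split into three. An odd strand then gives three plain strands, whereas an even strand obeys the rule
\begin{equation}\label{E:Rule}
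(\text{colour }k)\quad\longmapsto\quad
(\text{colour }k,\ \ \text{plain strand},\ \ \text{Thompson diagram of }k).
\end{equation}
Hence a colour always stays at the left end of its strand, and it leaves one copy of~$k$ behind at each splitting. We are interested in diagrams up to splitting. The quickest way to make this precise is to describe the homeomorphisms they define.

\subsection{Cells and regular maps}

\begin{defi}\label{D:Cell}
A \emph{cell} is an interval $J=[i3^{-m},(i+1)3^{-m}]$ with $i\in\ZZ$ and $m\ge0$. Its \emph{parity} is that of~$i$. We denote by~$\varphi_J$ the increasing affine map of~$[0,1]$ onto~$J$. For $u:[0,1]\to[0,1]$, the \emph{copy of~$u$ on~$J$} is $u^J=\varphi_J u\varphi_J\inv$.

A \emph{basic} map is a map $t\mapsto 3^jt+\beta$ with $j\in\ZZ$ and $\beta\in X$. An increasing homeomorphism between two intervals is \emph{regular} if it is piecewise basic, with a locally finite set of breakpoints included in~$A$.
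\end{defi}

Basic maps form a group that preserves $A$ and~$X$. If $J,J'$ are cells with the same parity, then $\varphi_{J'}\varphi_J\inv$ is basic. Conversely, a basic map sends every sufficiently short cell to a cell with the same parity. A cell is even if and only if its left endpoint is even. The two outer thirds of a cell have its parity, and the middle third has the other one.

\begin{lemm}\label{L:Regular}
Let $I,I'$ be compact intervals with even endpoints.

(i) There exists a regular map of~$I$ onto~$I'$.

(ii) The group~$R(I)$ of all regular maps of~$I$ onto itself is of type~$\tF_\infty$.
\end{lemm}

\begin{proof}
Cut $I$ and~$I'$ into cells. In both cases the parities alternate, beginning with an even cell and ending with an odd one. Trisecting a cell increases the number of cells by~$2$, so we can make the two numbers equal. Mapping the cells affinely, in order, gives~(i).

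For~(ii), we may thus assume $I=[0,2]$. Let $g$ be any increasing piecewise linear homeomorphism of~$[0,2]$ with slopes in~$3^\ZZ$ and breakpoints in~$A$. We have $g(0)=0$ and $3^j-1\in X$ for every~$j$, so $g(x)-x$ lies in~$X$ for every~$x$ in $A\cap I$. Hence $g$ is regular. Therefore $R(I)$ is the Higman--Thompson group~$F_{3,2}$, which is of type~$\tF_\infty$ by~\cite[Section~4]{Bro}.
\end{proof}

\subsection{Infinite shifted products}\label{SS:Shifted}

Let $C$ be the middle thirds Cantor set. A \emph{gap} is the closure of a component of $[0,1]\setminus C$; it is an odd cell. An increasing homeomorphism of~$[0,1]$ is called \emph{rigid} if it preserves~$C$ and is affine on every gap.

Each finite binary tree defines a subdivision of~$[0,1]$ into cells. The one-leaf tree gives $[0,1]$ itself. The tree~$t_1t_2$ gives the subdivision for~$t_1$ rescaled to the left third, then the middle third, then the subdivision for~$t_2$ rescaled to the right third. The even cells correspond to the leaves, and they alternate with gaps. So two trees with the same number of leaves define a regular rigid homeomorphism, which is not changed when corresponding leaves are split. Its restriction to~$C$ is the usual action of a pair of trees on the Cantor set~\cite{CFP}. From now on, we identify~$F$ with the group of these homeomorphisms. We recall that $F$ is torsion-free and non-abelian, and that it acts faithfully on~$C$.

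\begin{defi}\label{D:Shifted}
For $h$ an increasing homeomorphism of~$[0,1]$, let $\partial h$ be the copy of~$h$ on~$[0,\frac13]$ and $\overline h$ be its copy on~$[\frac23,1]$, both extended by the identity. For $k$ in~$F$, we put
$$k^\infty=\overline k\cdot\partial\overline k\cdot\partial^2\overline k\cdots.$$
\end{defi}

The factors are supported in the disjoint even cells $[2\cdot3^{-m},3^{1-m}]$, $m\ge1$. So $k^\infty$ is a rigid homeomorphism, it is regular on every subinterval of~$(0,1]$, and it fixes all points~$3^{-m}$. We have
\begin{equation}\label{E:Shifted}
(k\ell)^\infty=k^\infty\ell^\infty,\qquad k^\infty(t/3)=k^\infty(t)/3,
\end{equation}
and $k$ is determined by the germ of~$k^\infty$ at~$0$. The equality $k^\infty=\partial k^\infty\cdot\overline k$ is the splitting rule~\eqref{E:Rule}.

\subsection{Maps with colours}

We fix a subgroup~$K$ of~$F$.

\begin{defi}\label{D:KMap}
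An increasing homeomorphism~$g$ between two intervals is a \emph{$K$-map} if the following conditions hold at each point~$x$ of its domain, a side of~$x$ that lies outside the domain being ignored.

(i) If $x$ is not in~$A$, then $g$ is basic on a neighbourhood of~$x$.

(ii) If $x$ is in~$A\setminus X$, then $g$ is basic on a left neighbourhood of~$x$, and on a right neighbourhood of~$x$.

(iii) If $x$ is even, then $g(x)$ is even, $g$ is basic on a left neighbourhood of~$x$, and there exist $j$ in~$\ZZ$ and $k$ in~$K$ satisfying
\begin{equation}\label{E:Germ}
g(x+t)=g(x)+3^jk^\infty(t)\qquad\text{for all small }t\ge0.
\end{equation}
The element~$k$ of~\eqref{E:Germ} is the \emph{colour} of~$g$ at~$x$, denoted $\col(g,x)$.
\end{defi}

The colour is well defined: taking $t=3^{-m}$ determines~$j$, and then the germ of~$k^\infty$ determines~$k$.

Call \emph{strand} a map $\varphi_{J'}\varphi_J\inv:J\to J'$ with $J,J'$ odd cells, or a map $\varphi_{J'}k^\infty\varphi_J\inv:J\to J'$ with $J,J'$ even cells and $k$ in~$K$. Strands are $K$-maps. In the second case, the colour is~$k$ at the left endpoint and $1$ elsewhere.

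\begin{lemm}\label{L:KMaps}
(i) The class of $K$-maps is closed under composition, inversion, restriction to a subinterval, and locally finite juxtaposition. Whenever the terms are defined, we have
\begin{equation}\label{E:Cocycle}
\col(gh,x)=\col(g,h(x))\cdot\col(h,x).
\end{equation}

(ii) The set of points where a $K$-map has a non-trivial colour is locally finite. It is empty if and only if the map is regular.

(iii) If $g$ is a $K$-map and $x$ is in its domain, then the restriction of~$g$ to each sufficiently short cell of the domain that contains~$x$ is a strand.
\end{lemm}

\begin{proof}
A $K$-map respects the partition of~$\RR$ into $X$, $A\setminus X$ and $\RR\setminus A$. By~\eqref{E:Shifted}, the germs $3^jk^\infty$ compose like the elements $(j,k)$ of $\ZZ\times K$. The conditions at points of~$A$ are one-sided. This gives~(i).

As $k^\infty$ is regular away from~$0$, every point has a neighbourhood in which no other point has a non-trivial colour. Moreover, the germ~\eqref{E:Germ} is basic if and only if $k$ is~$1$. This gives~(ii).

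Point~(iii) is clear where $g$ is basic. In the situation of~\eqref{E:Germ}, for $m$ large and $0\le t\le1$, we have $g(x+3^{-m}t)=g(x)+3^{j-m}k^\infty(t)$, which describes a strand.
\end{proof}

\section{A twisted translation}\label{S:Twist}

We wish to consider periodic $K$-maps. The obvious period, namely the translation by~$2$, is itself a $K$-map, so it would be central in the resulting group. In this section, we construct a period that normalizes $K$-maps, preserves their colours, and has no non-trivial power that is a $K$-map.

\subsection{A self-similar homeomorphism}\label{SS:Gap}

Let $\mathcal M$ be the monoid of continuous nondecreasing maps of~$[0,1]$ to itself that fix $0$ and~$1$. It is complete for the uniform distance. For $u$ in~$\mathcal M$, let $\gap u$ be the element of~$\mathcal M$ that is the identity on~$C$ and is~$u^J$ on every gap~$J$. Let $\varphi_0,\varphi_1,\varphi_2$ be the increasing affine maps of~$[0,1]$ onto its three thirds. Then we have $\gap{uv}=\gap u\gap v$ and $\|\gap u-\gap v\|=\frac13\|u-v\|$, as well as
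\begin{equation}\label{E:Thirds}
\gap u\varphi_0=\varphi_0\gap u,\qquad \gap u\varphi_1=\varphi_1u,\qquad\gap u\varphi_2=\varphi_2\gap u.
\end{equation}
The whole construction relies on the following observation.

\begin{lemm}\label{L:Commute}
Every rigid homeomorphism~$h$ commutes with every map~$\gap u$.
\end{lemm}

\begin{proof}
Both products coincide with~$h$ on~$C$. For a gap~$J$, we have $h\varphi_J=\varphi_{h(J)}$, whence $h\gap u\varphi_J=\varphi_{h(J)}u=\gap u h\varphi_J$.
\end{proof}

\begin{lemm}\label{L:Fixed}
For each~$f$ in~$F$, there is a unique~$u_f$ in~$\mathcal M$ satisfying $u_f=\gap{f\gap{u_f}}$. It is a homeomorphism, and its inverse is~$u_{f\inv}$.
\end{lemm}

\begin{proof}
Put $\Psi_f(u)=\gap{f\gap u}$. By Lemma~\ref{L:Commute}, this is also $\gap{\gap u f}$, so $\Psi_f$ divides distances by~$9$, and it has a unique fixed point~$u_f$. The same lemma gives $\Psi_f(u)\Psi_{f'}(v)=\Psi_{ff'}(uv)$. By uniqueness, we deduce $u_fu_{f'}=u_{ff'}$ and $u_1=\id$.
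\end{proof}

\begin{defi}\label{D:Theta}
We fix $f\ne1$ in~$F$, and put $\lambda_1=u_f$ and $\lambda_0=\gap{u_f}$, so that we have
\begin{equation}\label{E:Lambda}
\lambda_0=\gap{\lambda_1},\qquad\lambda_1=\gap{f\lambda_0}.
\end{equation}
Let $\lambda$ be the homeomorphism of~$\RR$ that is the copy of~$\lambda_e$ on each cell of length~$1$ and parity~$e$. The \emph{twisted translation}~$\theta$ is defined by $\theta(x)=\lambda(x)+2$.
\end{defi}

The map~$\lambda$ fixes the integers and commutes with the translation by~$2$. So we have $\theta^m(x)=\lambda^m(x)+2m$. The quotient $\RR/\theta$ is a circle, and $[0,2)$ is a fundamental domain. Note that $\lambda\inv$ is obtained from~$f\inv$ in the same way as $\lambda$ is obtained from~$f$.

\subsection{Conjugating diagrams}

\begin{lemm}\label{L:Local}
For every cell~$J$, say of parity~$e$, there exists a regular map~$\gamma_J$ with domain~$J$ satisfying
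\begin{equation}\label{E:Local}
\lambda\varphi_J=\gamma_J\varphi_J\lambda_e.
\end{equation}
\end{lemm}

\begin{proof}
For a cell of length~$1$, take the identity. Assume \eqref{E:Local} for~$J$, and let $J_0,J_1,J_2$ be the thirds of~$J$. Then we have $\varphi_{J_i}=\varphi_J\varphi_i$, hence $\lambda\varphi_{J_i}=\gamma_J\varphi_J\lambda_e\varphi_i$. Now \eqref{E:Thirds} and~\eqref{E:Lambda} give
$$\lambda_e\varphi_i=\varphi_i\lambda_e\ \text{ for }i=0,2,\qquad
\lambda_0\varphi_1=\varphi_1\lambda_1,\qquad
\lambda_1\varphi_1=\varphi_1f\lambda_0.$$
So we can take for~$\gamma_{J_i}$ the restriction of~$\gamma_J$, except for $e=i=1$, where we take $\gamma_Jf^{J_1}$. In that case $J_1$ is even, so $f^{J_1}$ is regular.
\end{proof}

\begin{prop}\label{P:Twist}
(i) We have $\theta(A)=A$ and $\theta(X)=X$. If $g$ is a $K$-map, so is $\theta^mg\theta^{-m}$ for every integer~$m$, and its colour at~$\theta^m(x)$ is $\col(g,x)$.

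(ii) For $m\ne0$, the map~$\theta^m$ is not a $K$-map.
\end{prop}

\begin{proof}
(i) The translation by~$2$ is basic, so it is enough to consider $\lambda$ and~$\lambda\inv$. Lemma~\ref{L:Local} applies to both of them, and we treat~$\lambda$. By~\eqref{E:Local}, $\lambda$ agrees with a regular map at the endpoints of each cell. So it maps $A$ into~$A$ and $X$ into~$X$. As the same holds for~$\lambda\inv$, these inclusions are equalities.

Let $s=\varphi_{J'}h\varphi_J\inv$ be a strand, and let $e$ be the parity of $J$ and~$J'$. For $e=1$, the map~$h$ is the identity. For $e=0$, it is some~$k^\infty$, which is rigid, and $\lambda_0$ is~$\gap{\lambda_1}$. So $h$ commutes with~$\lambda_e$ in both cases. On~$\lambda(J)$, we deduce
$$\lambda s\lambda\inv
=\gamma_{J'}\varphi_{J'}\,\lambda_eh\lambda_e\inv\,\varphi_J\inv\gamma_J\inv
=\gamma_{J'}\,s\,\gamma_J\inv.$$
This is a $K$-map and, for $e=0$, \eqref{E:Cocycle} shows that it has the same colour as~$s$ at its left endpoint. By Lemma~\ref{L:KMaps}(iii), every point in the domain of~$g$ has a neighbourhood on which $g$ consists of one or two strands. The result follows.

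(ii) It suffices to show that $\lambda^m$ is not a $K$-map. On~$[1,2]$, it is the copy of $\lambda_1^m=\gap{f^m\lambda_0^m}$. Now $f^m\lambda_0^m$ is not the identity, as it coincides with~$f^m$ on~$C$. So $\lambda^m$ fixes $1+C$ pointwise, and it moves some point in each gap of~$1+C$. Choose $x$ in $(1+C)\setminus A$. Every neighbourhood of~$x$ contains infinitely many points of~$1+C$, and a whole gap. Hence $\lambda^m$ is affine on no neighbourhood of~$x$.
\end{proof}

\section{The simple group $S(K)$}\label{S:Simple}

We can now define our groups. Their simplicity comes from an abundance of elements with a small support.

\subsection{Periodic diagrams}

\begin{defi}\label{D:Group}
We denote by~$G$ the group of all $K$-maps of~$\RR$ onto itself that commute with~$\theta$. We put $S(K)=G'$ and $Q=G/G'$.

An \emph{arc} is an interval $I=[a,b]$ with $a,b$ even and $a<b<\theta(a)$. We denote by~$G(I)$ the group of all $K$-maps of~$I$ onto itself.
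\end{defi}

We consider $G(I)$ as a subgroup of~$G$, by letting $g$ act as $\theta^mg\theta^{-m}$ on~$\theta^m(I)$ and as the identity elsewhere. This is legal by Proposition~\ref{P:Twist}(i). Thus $G(I)$ consists of the elements of~$G$ that are supported in $\bigcup_m\theta^m(I)$, and we have $gG(I)g\inv=G(g(I))$ for $g$ in~$G$.

\begin{lemm}\label{L:Transitive}
Assume that $x_0<\dots<x_p$ and $y_0<\dots<y_p$ are even points with $x_p=\theta(x_0)$ and $y_p=\theta(y_0)$. Then some element of~$G$ maps $x_i$ to~$y_i$ for every~$i$. In particular, $G$ is transitive on arcs.
\end{lemm}

\begin{proof}
Map each $[x_i,x_{i+1}]$ regularly onto $[y_i,y_{i+1}]$ using Lemma~\ref{L:Regular}, and extend so as to commute with~$\theta$. We obtain a $K$-map by Proposition~\ref{P:Twist}(i).
\end{proof}

\begin{lemm}\label{L:Generate}
The subgroups~$G(I)$ generate~$G$, and each of them projects onto~$Q$.
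\end{lemm}

\begin{proof}
Let $H$ be the subgroup they generate. By Lemma~\ref{L:Regular}, two even points that are interior to the same arc lie in the same $H$-orbit. As $X$ is dense and the interiors of arcs cover the connected space~$\RR$, the group~$H$ is transitive on~$X$.

Let $g$ belong to~$G$. After multiplying by an element of~$H$, we may assume that $g$ fixes~$0$, hence $2$ as well. Choose an even point~$b$ in~$(0,2)$. Then $b$ and~$g(b)$ are interior to some arc~$[0,c]$. After multiplying by an element of~$G([0,c])$, we may assume that $g$ fixes $0$ and~$b$. Then $g$ lies in $G([0,b])\,G([b,2])$. So we have $H=G$.

By Lemma~\ref{L:Transitive}, the subgroups~$G(I)$ are pairwise conjugate. So they have the same image in~$Q$, and this image is all of~$Q$.
\end{proof}

\subsection{Simplicity}

We use the classical double commutator argument, see for instance~\cite{Eps}. It has to take place on the circle, and this is where the twist is needed.

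\begin{lemm}\label{L:Faithful}
The action of~$G$ on~$\RR/\theta$ is faithful.
\end{lemm}

\begin{proof}
An element that acts trivially is a deck transformation of the covering $\RR\to\RR/\theta$, hence a power of~$\theta$. By Proposition~\ref{P:Twist}(ii), it is the identity.
\end{proof}

\begin{prop}\label{P:Simple}
The group~$S(K)$ is infinite, left-orderable, and simple.
\end{prop}

\begin{proof}
Write $S$ for~$S(K)$. The group~$G([0,\frac43])$ includes a copy of~$F$, so $S$ is not trivial. Enumerate the rationals, and declare $g<h$ if $g(x)<h(x)$ holds at the first rational where $g$ and~$h$ differ. This is a left-invariant linear ordering on~$S$. In particular, $S$ is torsion-free and infinite.

Let $N$ be a normal subgroup of~$S$ that contains some $g\ne1$. By Lemma~\ref{L:Faithful}, there is an arc~$I$ such that $I$ and~$g(I)$ have disjoint images in~$\RR/\theta$. Let $u,v$ belong to $G(I)\cap S$. Then $w=u\cdot gu\inv g\inv$ lies in~$N$, and $gu\inv g\inv$ commutes with $u$ and~$v$. So we have $[u,v]=[w,v]\in N$.

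Cut $I$ into three arcs $I_1,I_2,I_3$, and let $u,v$ now be any elements of~$G(I_1)$. By Lemma~\ref{L:Generate}, there exist $u_2$ in~$G(I_2)$ and $v_3$ in~$G(I_3)$ such that $uu_2$ and~$vv_3$ lie in~$S$. We deduce $[u,v]=[uu_2,vv_3]\in N$. So $N$ includes~$G(I_1)'$. Any arc~$J$ is $h(I_1)$ for some~$h$ in~$G$. Multiplying $h$ on the right by an element of~$G(I_1)$, we may assume $h\in S$. Hence $N$ includes the subgroup~$L$ generated by all groups~$G(J)'$.

The subgroup~$L$ is normal in~$G$, and it remains to see that $G/L$ is abelian. Let $J$ be an arc and $u$ belong to~$G(J)$. Choose an arc~$J^+$ whose interior includes~$J$. By Lemma~\ref{L:Regular}, $u$ is conjugate in~$G(J^+)$, hence equal modulo~$L$, to an element supported in an arbitrarily short subarc of~$J^+$. Now, if the images of two arcs do not cover the circle, these arcs are included in one arc, up to powers of~$\theta$. Elements supported in them thus commute modulo~$L$. So any two of the generators of Lemma~\ref{L:Generate} commute modulo~$L$. We deduce $S\subseteq L\subseteq N$.
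\end{proof}

\section{Colourings and finiteness properties}\label{S:Finite}

It remains to compare the finiteness properties of~$K$ and of~$S(K)$. We go from~$K$ to~$G(I)$, then from~$G(I)$ to~$S(K)$, and finally from~$S(K)$ back to~$K$. Throughout the section, $n$ is a positive integer.

\subsection{General tools}\label{SS:Tools}

Type~$\tF_n$ is preserved under group extensions~\cite[Section~7.2]{Geo}. We also use the following four results.

\smallskip
(T1) \emph{Brown's criterion} \cite{Bro}, \cite[Section~7.3]{Geo}. Assume that a group acts cellularly on an $(n-1)$-connected CW-complex, with finitely many orbits of cells of dimension at most~$n$. Assume that the stabilizer of each cell fixes it pointwise and is of type~$\tF_n$. Then the group is of type~$\tF_n$.

\smallskip
(T2) \emph{$\Sigma$-invariants.} With a group~$H$ of type~$\tF_n$ are associated sets $\Sigma^0(H)\supseteq\dots\supseteq\Sigma^n(H)$ of non-zero homomorphisms $H\to\RR$, the first of which contains all of them. A subgroup~$N$ that includes~$H'$ is of type~$\tF_n$ if and only if every non-zero homomorphism $H\to\RR$ vanishing on~$N$ lies in~$\Sigma^n(H)$ \cite{BiR,Ren}. Moreover, we have Meinert's inequality \cite{Geh,BiG}: if $H_1,H_2$ are of type~$\tF_m$, if $\chi_1,\chi_2$ are non-zero, and if $\chi_1+\chi_2$ is not in $\Sigma^m(H_1\times H_2)$, then $\chi_1\notin\Sigma^q(H_1)$ and $\chi_2\notin\Sigma^{m-q}(H_2)$ hold for some~$q$ with $0\le q\le m$.

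\smallskip
(T3) \emph{Quasi-retracts} \cite{Alo}. For finitely generated groups $H_1,H_2$, one says that $H_1$ is a quasi-retract of~$H_2$ if there are coarsely Lipschitz maps $\iota:H_1\to H_2$ and $\rho:H_2\to H_1$ such that $\rho\iota$ is at bounded distance from the identity. In that case, if $H_2$ is of type~$\tF_n$ (\emph{resp.}~$\tFP_n$), so is~$H_1$. In particular, these properties are quasi-isometry invariants.

\smallskip
(T4) \emph{Subgroups of~$F$} \cite{BGK}. For every~$n$, the group~$F$ has a subgroup of type~$\tF_n$ that is not of type~$\tFP_{n+1}$.

\smallskip
We need (T2) through the following standard consequence.

\begin{lemm}\label{L:Kernel}
Let $H_1,\dots,H_p$ be groups of type~$\tF_n$, with $p\ge n+1$. Let $\pi$ be a homomorphism of $H=H_1\times\dots\times H_p$ to an abelian group, whose restriction to each factor is surjective. Then the kernel of~$\pi$ is of type~$\tF_n$.
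\end{lemm}

\begin{proof}
Let $\chi:H\to\RR$ be non-zero on each factor, and assume $\chi\notin\Sigma^m(H)$ with $m\le n$. We claim that $m\ge p$ holds, whatever the number~$p$ of factors. For $p=1$, this is because $\Sigma^0$ contains all non-zero homomorphisms. For $p>1$, apply Meinert's inequality to $H_1$ and $H_2\times\dots\times H_p$. We have $q\ge1$ for the same reason, and $m-q\ge p-1$ by induction.

So, for $p\ge n+1$, every such~$\chi$ lies in~$\Sigma^n(H)$. Now a non-zero homomorphism that vanishes on the kernel of~$\pi$ factors through~$\pi$, hence it is non-zero on each factor.
\end{proof}

\subsection{Using a contractible set of colours}\label{SS:Complex}

As in~\cite[Section~3]{Deh}, we let diagrams act on colourings of the initial positions. Here it is convenient to take the colours in a contractible complex on which $K$ acts.

\begin{prop}\label{P:Arc}
If $K$ is of type~$\tF_n$, so is~$G(I)$ for every arc~$I$.
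\end{prop}

\begin{proof}
In this proof we say \emph{face} for a cell of a CW-complex. Let $E$ be the universal cover of a classifying space for~$K$ with one vertex and a finite $n$-skeleton. We identify the vertex set of~$E$ with~$K$. The group~$K$ freely permutes the faces of~$E$. We choose one face in each orbit, the chosen vertex being~$1$.

Write $I=[a,b]$ and $X_I=X\cap[a,b)$. Let $\Col$ be the set of all maps $c:X_I\to E$ that take the value~$1$ outside a finite set. It is the directed union of the products~$E^M$ for $M$ a finite subset of~$X_I$. So it is a contractible CW-complex. Its faces are the families $(e_x)_{x\in X_I}$ of faces of~$E$ with $e_x=1$ for almost all~$x$. For $g$ in~$G(I)$, we define $g\act c$ by pushing the colours along the strands:
$$(g\act c)(g(x))=\col(g,x)\cdot c(x).$$
By Lemma~\ref{L:KMaps}(i) and~(ii), this is a cellular action of~$G(I)$ on~$\Col$.

Call a face~$(e_x)$ \emph{reduced} if every~$e_x$ is one of the chosen faces. We claim that every orbit contains a reduced face. Given~$(e_x)$, let $M$ be the finite set of all~$x$ with $e_x\ne1$. For $x$ in~$M$, let $k_x$ be the element of~$K$ such that $k_xe_x$ is a chosen face. Pick pairwise disjoint cells $J_x\subseteq I$, for $x$ in~$M$, such that $J_x$ has left endpoint~$x$. Let $g$ be the copy of~$k_x^\infty$ on each~$J_x$, and the identity elsewhere. Then $g$ has colour~$k_x$ at each~$x$ in~$M$, and colour~$1$ at all other points. So $g\act(e_x)$ is reduced.

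A reduced face of dimension~$d$ is specified by points $x_1<\dots<x_p$ in~$X_I$ with $p\le d$, and by chosen faces $e_{x_1},\dots,e_{x_p}$ whose dimensions are positive and add up to~$d$. All other entries are~$1$. The subgroup~$R(I)$ moves the points without changing the entries. By Lemma~\ref{L:Regular}(i), it has at most two orbits on such $p$-tuples, according to whether $x_1$ is~$a$ or not. Hence there are finitely many orbits of faces of dimension at most~$n$.

Finally, assume that $g$ stabilizes the above reduced face. It preserves the set $\{x_1,\dots,x_p\}$ and it is increasing, so it fixes each~$x_i$. As $K$ acts freely on faces, we have $\col(g,x_i)=1$. At any other point~$x$, both $e_x$ and~$e_{g(x)}$ are~$1$, and we find $\col(g,x)=1$ again. So the stabilizer consists of the regular maps that fix $x_1,\dots,x_p$. It fixes the face pointwise. It is a finite product of groups~$R(J)$, so it is of type~$\tF_\infty$ by Lemma~\ref{L:Regular}(ii). We conclude by~(T1).
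\end{proof}

\subsection{From arcs to the circle}

\begin{prop}\label{P:Positive}
If $K$ is of type~$\tF_n$, so is~$S(K)$.
\end{prop}

\begin{proof}
Let $P$ be the order complex of the poset of all subsets of~$X/\theta$ whose size lies between $n+1$ and~$2n+1$. We apply~(T1) to the action of~$S(K)$ on~$P$.

First, $P$ is $(n-1)$-connected. Indeed, the poset of all finite subsets of~$X/\theta$ of size at least~$n+1$ is directed, so its order complex is contractible. It is obtained from~$P$ by adding the sets~$M$ of size $p\ge2n+2$, by increasing size. Adding~$M$ amounts to coning off the complex of its proper subsets of size at least~$n+1$. Taking complements in~$M$ identifies the latter with the barycentric subdivision of the $(p-n-2)$-skeleton of a simplex, which is $(n-1)$-connected since we have $p-n-2\ge n$. Hence these additions do not change the homotopy groups in degrees at most~$n-1$.

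Next, let $M$ be a vertex of~$P$, of size~$p$. Its preimage in~$X$ is an increasing sequence $(x_i)_{i\in\ZZ}$ with $x_{i+p}=\theta(x_i)$. As $p$ is at least~$2$, the intervals $I_i=[x_{i-1},x_i]$ are arcs. The subgroup of~$G$ that fixes every~$x_i$ is
$$G_M=G(I_1)\times\dots\times G(I_p).$$
By Lemma~\ref{L:Transitive}, $G$ is transitive on the vertices of size~$p$. By Lemma~\ref{L:Generate}, we have $G=S(K)\,G_M$, so $S(K)$ is transitive on them as well. Each vertex is the largest element of finitely many chains only. Hence $S(K)$ has finitely many orbits of simplices.

Finally, let $H$ be the stabilizer in~$S(K)$ of a chain with largest element~$M$. The elements of the chain have distinct sizes, so $H$ fixes the corresponding simplex pointwise. Each element of~$H$ shifts the sequence~$(x_i)$, and this defines a homomorphism of~$H$ to~$\ZZ$. Its kernel is $S(K)\cap G_M$, that is, the kernel of the projection $G_M\to Q$. Now $G_M$ has at least $n+1$ factors. Each of them is of type~$\tF_n$ by Proposition~\ref{P:Arc}, and it projects onto~$Q$ by Lemma~\ref{L:Generate}. By Lemma~\ref{L:Kernel}, $S(K)\cap G_M$ is of type~$\tF_n$, and therefore so is~$H$.
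\end{proof}

\subsection{Recovering $K$ from the colours}

For the converse direction, it is enough to follow one strand.

\begin{prop}\label{P:Retract}
If $K$ is finitely generated, it is a quasi-retract of~$S(K)$.
\end{prop}

\begin{proof}
By Propositions~\ref{P:Arc} and~\ref{P:Positive}, the groups $G(I)$ and~$S(K)$ are finitely generated, and so is~$Q$ by Lemma~\ref{L:Generate}. Let $\pi:G\to\ZZ^r$ be the projection onto the quotient of~$Q$ by its torsion subgroup, and let $S^+$ be the kernel of~$\pi$. Then $S(K)$ has finite index in~$S^+$, so it suffices to prove that $K$ is a quasi-retract of~$S^+$. We use word metrics in which $g$ is adjacent to~$sg$ for each generator~$s$.

Define $\rho:S^+\to K$ by $\rho(g)=\col(g,0)$. By~\eqref{E:Cocycle}, we have
$$\rho(sg)=\col(s,g(0))\cdot\rho(g).$$
For $s$ in~$G$, Proposition~\ref{P:Twist}(i) gives $\col(s,\theta(x))=\col(s,x)$. Moreover, $s$ has a non-trivial colour at finitely many points of~$[0,2)$ only. So $\col(s,x)$ takes finitely many values when $s$ ranges over a finite generating set and $x$ ranges over~$X$. Hence $\rho$ is Lipschitz.

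Choose $r$ disjoint arcs in~$[\frac43,2]$. By Lemma~\ref{L:Generate}, the $i$th basis vector of~$\ZZ^r$ has a preimage under~$\pi$ that is supported in the $i$th arc. These preimages commute, so we obtain a homomorphism $\sigma:\ZZ^r\to G([\frac43,2])$ with $\pi\sigma=\id$. For $k$ in~$K$, extend $k^\infty$ by the identity into an element of~$G([0,\frac43])$, and put
$$\iota(k)=k^\infty\cdot\sigma(\pi(k^\infty))\inv.$$
The groups $G([0,\frac43])$ and~$G([\frac43,2])$ commute. So $\iota$ is a homomorphism of~$K$ into~$S^+$, and it is Lipschitz. The second factor is the identity on~$[0,1]$, whence $\rho(\iota(k))=\col(k^\infty,0)=k$.
\end{proof}

Gathering Propositions~\ref{P:Simple}, \ref{P:Positive} and~\ref{P:Retract}, and applying~(T3), we obtain our main result.

\begin{prop}\label{P:Main}
Let $K$ be a finitely generated subgroup of~$F$. Then $S(K)$ is a finitely generated left-orderable simple group, and $K$ is a quasi-retract of it. For every~$n$, the group~$S(K)$ is of type~$\tF_n$ if and only if $K$ is. If $S(K)$ is of type~$\tFP_n$, so is~$K$.
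\end{prop}

\begin{coro}\label{C:Separate}
For every $n\ge1$, there exists a left-orderable, hence torsion-free, simple group that is of type~$\tF_n$ but not of type~$\tFP_{n+1}$, hence not of type~$\tF_{n+1}$.
\end{coro}

\begin{proof}
Apply Proposition~\ref{P:Main} to a subgroup provided by~(T4).
\end{proof}

\begin{coro}
There are infinitely many quasi-isometry classes of finitely presented left-orderable simple groups.
\end{coro}

\begin{proof}
For $n\ge2$, the groups of Corollary~\ref{C:Separate} are finitely presented. By~(T3), no two of them are quasi-isometric.
\end{proof}

\section{Miscellanea}

We finish with two comments and two questions.

\subsection{Actions on the circle}

By Lemma~\ref{L:Faithful}, the groups of Corollary~\ref{C:Separate} are also groups of orientation preserving homeomorphisms of the circle. The hypothesis $f\ne1$ is used only to obtain that lemma. For $f=1$, the map~$\theta$ is the ordinary translation by~$2$, and it is a non-trivial central element of~$G$.

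\subsection{Trivial colours}

For $K=\{1\}$, Proposition~\ref{P:Main} gives a left-orderable simple group of type~$\tF_\infty$. We thus recover the existence result of~\cite{HL2}, using powers of~$3$ as the only slopes.

\subsection{Further questions}

When torsion is allowed, simple groups also separate the homological finiteness properties from the homotopical ones~\cite{LSW}. We do not know whether the same holds here.

\begin{ques}
Does there exist a left-orderable simple group of type~$\tFP_\infty$ that is not finitely presented?
\end{ques}

Our colours are taken in~$F$ because the splitting rule~\eqref{E:Rule} turns each of them into a finite diagram. Braid groups on three strands or more do not embed in~$F$, so they would require another rule.

\begin{ques}
Is every braid group a quasi-retract of a left-orderable simple group of type~$\tF_\infty$?
\end{ques}

\section*{Index of terms and notation}

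{\small
\noindent
\begin{tabular}{@{}p{0.48\textwidth}p{0.48\textwidth}@{}}
$A$, $X$, even point: Sec.~\ref{S:Diagrams} & $K$-map, colour, $\col(g,x)$: Def.~\ref{D:KMap}\\
arc: Def.~\ref{D:Group} & $\lambda$, $\lambda_0$, $\lambda_1$, $\theta$: Def.~\ref{D:Theta}\\
basic map, regular map: Def.~\ref{D:Cell} & quasi-retract: Sec.~\ref{SS:Tools}\\
$C$, gap, rigid map: Sec.~\ref{SS:Shifted} & $R(I)$: Lemma~\ref{L:Regular}\\
cell, parity, $\varphi_J$, $u^J$: Def.~\ref{D:Cell} & $S(K)$, $G$, $G(I)$, $Q$: Def.~\ref{D:Group}\\
$\partial$, $k^\infty$: Def.~\ref{D:Shifted} & strand: after Def.~\ref{D:KMap}\\
$\gamma_J$: Lemma~\ref{L:Local} & $\gap u$: Sec.~\ref{SS:Gap}
\end{tabular}}

\end{document}
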